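# True branched Willmore spheres need not be conformally minimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bryant proved that every immersed Willmore sphere in $\mathbb R^3$ is a Möbius transform of a minimal surface, so that its energy is a multiple of $4\pi$. We show that both statements fail for true branched Willmore spheres, that is, those whose first residues all vanish. One counterexample has four branch points, the least possible number, and energy between $12\pi$ and $16\pi$. Moreover, the energies of true branched Willmore spheres are dense modulo $4\pi$.

## 1. Introduction

Let $f$ be a surface in $\mathbb R^3$ with unit normal $\nu$, second fundamental form $A$, Gauss curvature $K$ and mean curvature $H$, where $\Delta f=2H\nu$. Put
$$W(f)=\int H^2\,d\mu,\qquad E(f)=\int (H^2-K)\,d\mu .$$
The measure $(H^2-K)\,d\mu$ is Möbius invariant. Its density is nonnegative and vanishes exactly at umbilics.

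A *branched Willmore sphere* is a branched conformal immersion $f:\hat{\mathbb C}\to\mathbb R^3$ (see §2) which, off a finite set, is smooth and solves $\Delta H+2H(H^2-K)=0$. Its *first residue* at $p$ is the integral of a closed form over a small loop around $p$:
$$\gamma(p)=\oint *\,(\nu\,dH-H\,d\nu-H^2\,df)\in\mathbb R^3 .$$
Following Rivière and [MR], $f$ is *true* if all first residues vanish. This means that $W$ is also stationary under variations that translate the singular points. We call $f$ *conformally minimal* if some Möbius transform of it is a minimal surface in $\mathbb R^3$, possibly a plane.

### Previous results

- Bryant [B1] proved that immersed Willmore spheres are conformally minimal, by showing that a holomorphic quartic differential $\mathcal Q$ must vanish.
- Lamm and Nguyen [LN] proved that $\mathcal Q$ has at most double poles at singular points. They extended Bryant's theorem to spheres with at most three singular points, counted with multiplicity.
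- Michelat and Rivière [MR] extended it to those true branched spheres that arise as limits or bubbles of immersed Willmore surfaces. See also [BLM].
- Martino's preprint [Ma] states it for branched spheres solving the weak Willmore equation against *all* smooth test functions on the domain. This hypothesis is stronger than being true, since for a true surface the equation may still contain derivatives of Dirac masses [MR].
- In the other direction, Chen and Li [CL] found singular Willmore spheres with non-quantized energy by forcing the surface through prescribed points. These are not true: their residues are the constraint forces.

These works leave open the classification problem for true branched spheres.

> Is every true branched Willmore sphere conformally minimal? Is its energy at least a multiple of $4\pi$?

The answer to both questions is no.

**Theorem A.** *There is a true branched Willmore sphere $f$ with*
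$$12\pi<W(f)<16\pi .$$
*It is not conformally minimal and is not a multiple cover. It has exactly four branch points, each of multiplicity two, and is a smooth immersion elsewhere. Its quartic differential has a double pole at each branch point and has no zeros.*

The number four and the bound $12\pi$ cannot be lowered. Every true branched Willmore sphere that is not conformally minimal has at least four branch points and $W>12\pi$ (§4).

**Theorem B.** *For every odd $k\ge5$ there is a true branched Willmore sphere $f_k$, of total branching order $2k-2$, with $E(f_k)=e_k$ and $W(f_k)=4\pi k+e_k$, where*
$$4\pi>e_5>e_7>\cdots>0,\qquad e_k\to0 .$$
*No $f_k$ is conformally minimal. Each $f_k$ doubly covers a branched projective plane, which minimizes $W$ among all branched projective planes in $\mathbb R^3$ of total branching order $k-1$.*

For $k=5$ this projective plane has energy below $12\pi$, which is the minimum for immersed projective planes [B2, Ku].

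**Corollary C.** *The values of $E$ on true branched Willmore spheres are dense in $[0,\infty)$. The values of $W$ are dense modulo $4\pi$.*

### The idea

A description of $\mathcal Q$ is given by Burstall, Musso and Pember [BMP, §4]. Let $\hat f$ be the second envelope of the mean curvature spheres of $f$. In their notation,
$$\mathcal Q(Z,Z,Z,Z)=2\big([[\beta_Z,\mathrm{I\!I}_Z],\mathrm{I\!I}_Z],(\hat\beta_0)_Z\big).\tag{1}$$
For a Willmore surface in $S^3$ the first factor vanishes only at umbilics, and $\hat\beta_0$ is the differential of $\hat f$. So $\mathcal Q$ measures the motion of the second envelope. When $\mathcal Q\equiv0$, that envelope is a point, as Bryant found, and $W/4\pi$ counts the sheets through this point.

Our construction can be viewed in this picture: we lower the energy by pulling sheets off that point. Done globally, in a symmetry class containing no umbilic surface, this traps a minimizer strictly between two quantized levels (§§3–4). Done locally and repeatedly, it drives $E$ to zero (§§5–6).

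Several ingredients come from elsewhere. The symmetries are those of the Morin and Boy surfaces, as in [Ku]. The comparison surfaces are minimal hérissons [RT]. The local surgery is inspired by Taubes's grafting [Ta] and by the energy comparison of Bauer and Kuwert [BK].

## 2. Results used

A *$W^{2,2}$ conformal immersion* is a $W^{2,2}_{\rm loc}$ map with induced metric $e^{2u}|dz|^2$, where $u\in L^\infty_{\rm loc}$. A *branched immersion* $f:\hat{\mathbb C}\to\mathbb R^3$ is a continuous map which is a $W^{2,2}$ conformal immersion off a finite set and has finite area and finite $\int|A|^2d\mu$.

**(F1) Branch points** [KL, Theorem 3.1]. A $W^{2,2}$ conformal immersion of a punctured disc, with finite area and finite $\int|A|^2$, extends in $W^{2,2}$ across the puncture. Moreover $u=m\log|z|+\omega$, with $m\ge0$ an integer and $\omega$ continuous, and
$$-\Delta u=Ke^{2u}-2\pi m\delta_0 .$$

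We call $m=m(p)$ the branching order and $m+1$ the multiplicity, and put $b(f)=\sum_p m(p)$. Then $\int K\,d\mu=2\pi(2+b)$. This integral is also $4\pi$ times the degree $N(f)\in\mathbb Z$ of the Gauss map $\nu\in W^{1,2}$. Hence
$$N(f)=1+\tfrac12 b(f),\qquad W(f)=4\pi N(f)+E(f).\tag{2}$$

**(F2) Inversion** [KL, §3]. If $I_x$ is the inversion centred at $x$, then
$$W(I_x\circ f)=W(f)-4\pi\sum_{p\in f^{-1}(x)}(m(p)+1).$$
So every point has at most $W(f)/4\pi$ preimages, counted with multiplicity. Also, a conformally minimal $f$ has $W(f)\in4\pi\mathbb Z$.

**(F3) Conformal factor** [KL, Corollary 2.5]. If a $W^{2,2}$ conformal immersion of the unit disc $D$ has $\int|A|^2\le4\pi$, then
$$\|u\|_{L^\infty(D_{1/2})}+\|\nabla u\|_{L^2(D_{1/2})}\le C(1+\|u\|_{L^1(D)}).$$

**(F4) Weak immersions** [R1, R2, LMR]. A map in $W^{2,2}\cap W^{1,\infty}$ with uniformly nondegenerate induced metric is a $W^{2,2}$ conformal immersion in suitable bi-Lipschitz charts. A $W^{2,2}$ conformal immersion $f$ of a disc which is critical for $W$ under all variations $f+t\varphi$, $\varphi\in C_c^\infty$, is a smooth Willmore immersion.

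**(F5) Removability** [KS, BR]. A branched Willmore sphere is a smooth immersion near any point $p$ with $m(p)=0$ and $\gamma(p)=0$.

**(F6) The quartic** [B1], [LN, Theorems 3.1 and 3.3]. On a branched Willmore sphere, $\mathcal Q$ is holomorphic wherever $f$ is a smooth immersion. It has at most double poles at the remaining points. If $\mathcal Q\equiv0$, then $f$ is conformally minimal.

Finally, let $f$ be a branched Willmore sphere and let $\eta$ be a cutoff equal to $1$ near $p$ and supported in a small disc about $p$. In the first variation of $W$ on an annulus containing the support of $d\eta$, only the boundary term survives. Up to a sign fixed by orientation, this gives
$$\frac{d}{dt}\Big|_{t=0}W(f+t\eta a)=\pm\, a\cdot\gamma(p),\qquad a\in\mathbb R^3.\tag{3}$$

## 3. A symmetric minimization problem

Let $R_\phi$ be the rotation through $\phi$ about the $x_3$-axis. We treat two cases together.

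| Case | $\tau(z)$ | Order of $\tau$ | $R$ |
|---|---|---|---|
| $n=2$ | $-i/\bar z$ | 4 | $R_{\pi/2}$ |
| $n=3$ | $-1/\bar z$ | 2 | identity |

The group $\Gamma=\langle\tau\rangle$ acts freely on $\hat{\mathbb C}$, except that $\tau^2$ fixes $0$ and $\infty$ when $n=2$. Let $\mathcal C$ be the set of branched immersions such that
$$f\circ\tau=M\circ f$$
for some Möbius transformation $M$ of $S^3=\mathbb R^3\cup\{\infty\}$ conjugate to $R$. The branch points are not prescribed. Put $\mathcal C_\Lambda=\{f\in\mathcal C:W(f)\le\Lambda\}$.

**Competitors.** We shall modify $f\in\mathcal C$ on a disc and copy the modification to the $\Gamma$-translates of that disc by powers of $M$. If the result passes through $\infty$, we move it off by a Möbius transformation. This changes neither $E$ nor the branching orders.

In each case the result is a branched immersion of a Riemann surface of genus zero. It is equivariant under a fixed-point-free anticonformal automorphism of the same order as $\tau$. After uniformization, this automorphism is conjugate into $O(3)$. All orientation-reversing elements of order four in $O(3)$ are conjugate, and $-I$ is the only fixed-point-free involution of $S^2$ in $O(3)$. So the result belongs to $\mathcal C$ after reparametrization.

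**Lemma 1.** *If $\mathcal C_\Lambda\neq\emptyset$, then $E$ attains its infimum on $\mathcal C_\Lambda$.*

*Proof.* We adapt [KL, Proposition 4.1]. Let $(g_j)$ be a minimizing sequence. We pass to subsequences without comment. By (2), the numbers $b(g_j)$ are bounded and $\int|A_j|^2=2W+2E\le4\Lambda$.

Choose a finite $\Gamma$-invariant set $S$ containing the limits of the branch points and all atoms of mass at least $4\pi$ of the weak limit of $|A_j|^2d\mu_j$. Write the induced metrics as $e^{2u_j}$ times the round metric. By (F1),
$$-\Delta u_j=K_je^{2u_j}-1-2\pi\sum_p m_j(p)\delta_p .$$
The right sides are bounded as measures. After dilating $g_j$ so that $u_j$ has mean zero, the $u_j$ are therefore bounded in $L^1$. By (F3) they are locally bounded in $L^\infty\cap W^{1,2}$ off $S$. Since $\Delta g_j=2e^{2u_j}H_j\nu_j$, suitable translates of $g_j$ are bounded in $W^{2,2}_{\rm loc}(\hat{\mathbb C}\setminus S)$.

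Next we arrange an area bound. The last equation holds across the branch points, so Simon's monotonicity formula [Si] applies. It gives
$$\mu_j\big(g_j^{-1}B_r(x)\big)\le C\Lambda r^2\quad\text{for all }x,r,$$
$$\int_{g_j^{-1}B_1(x)}(1+H_j^2)\,d\mu_j\ge c>0\quad\text{for }x\in g_j(\hat{\mathbb C}).$$
A large ball $B_r(0)$ contains at least $c'r^3$ disjoint balls of radius $2$. If the surface met all the concentric unit balls, we would get $cc'r^3\le C\Lambda r^2+\Lambda$, which fails for large $r$. So along a subsequence all the surfaces miss one fixed unit ball.

Invert in that ball. This preserves $\mathcal C_\Lambda$, $E$ and the local bounds. The images are now uniformly bounded, and hence so are the areas.

Thus $g_j$ converges off $S$, locally uniformly and weakly in $W^{2,2}_{\rm loc}$, to a $W^{2,2}$ conformal immersion $f$. The normals and conformal factors converge almost everywhere and locally boundedly, so the second fundamental forms converge weakly in $L^2_{\rm loc}$. Therefore area, $\int|A|^2$, $W$ and $E$ are lower semicontinuous. By (F1), $f$ is a branched immersion, with $W(f)\le\Lambda$ and $E(f)\le\inf_{\mathcal C_\Lambda}E$.

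It remains to check the symmetry. Write $g_j\circ\tau=M_j\circ g_j$. The fibres of $f$ are finite by (F2). So there are $p_1,p_2,p_3\notin S$ such that the points $f(p_i)$ are distinct and the points $f(\tau p_i)$ are distinct. The Möbius group acts properly on triples of distinct points. Hence $M_j\to M$, and $f\circ\tau=M\circ f$.

A finite-order element of the Möbius group $O^+(4,1)$ is conjugate into $O(4)$, so its characteristic polynomial determines its conjugacy class. Since $M^4=1$, it follows that $M$ is conjugate to $R$. ∎

**Lemma 2.** *Every minimizer $f$ of $E$ on $\mathcal C_\Lambda$ is a true branched Willmore sphere. It is a smooth immersion wherever $m(p)=0$, and $E(f)>0$.*

*Proof.* First,
$$g\in\mathcal C,\quad N(g)=N(f)\quad\Longrightarrow\quad E(g)\ge E(f).\tag{4}$$
Otherwise (2) would give $W(g)<W(f)\le\Lambda$, contradicting minimality.

*Smoothness.* Let $D$ be a closed disc without branch points whose $\Gamma$-translates are disjoint. Let $\varphi$ be smooth and supported in its interior. By (F4), for small $t$ the map $f+t\varphi$ is a branched immersion, for its own conformal structure, with the same branching orders as $f$.

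Copy this variation to the translates of $D$. By Möbius invariance, the change in $E$ is multiplied by $|\Gamma|$. So (4) gives $E(f+t\varphi)\ge E(f)$, and (2) gives $W(f+t\varphi)\ge W(f)$. By (F4), $f$ is a smooth Willmore immersion off a finite set.

*Residues.* We use symmetric criticality [Pa]. Let $p$ be any point and $\Gamma_p$ its stabilizer. Choose a small $\Gamma_p$-invariant disc $D$ about $p$ and an invariant cutoff $\eta\in C_c^\infty(D)$ equal to $1$ near $p$. For a conformal vector field $\xi$ on $S^3$, put
$$f_t^\xi(q)=\exp\big(t\eta(q)\xi\big)\,f(q),\qquad L(\xi)=\frac d{dt}\Big|_{t=0}E(f_t^\xi).$$
Near $p$ the map $f^\xi_t$ is a Möbius transform of $f$. So the branching orders do not change, and the energy density changes only on a compact annulus on which $f$ is smooth. In particular, $L$ is well defined and linear.

For $\tau^j\in\Gamma_p$ we have
$$f_t^{\operatorname{Ad}(M^j)\xi}\circ\tau^j=M^j\circ f_t^\xi .$$
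Hence $L$ is invariant under this action of $\Gamma_p$. If $\xi$ is itself invariant, then $f_t^\xi|_D$ extends to a competitor in $\mathcal C$, and (4) gives $L(\xi)=0$. Averaging over $\Gamma_p$ shows that $L\equiv0$.

Taking $\xi$ to be a translation and using (2) and (3), we get $\gamma(p)=0$. By (F5), $f$ is a smooth immersion wherever $m(p)=0$.

*Positivity.* Suppose $E(f)=0$. Off its branch points, $f$ is then a local diffeomorphism from a connected surface into a round sphere $\Sigma_0$. Its Jacobian therefore has constant sign. The relation $f\circ\tau=M\circ f$ shows that $M$ preserves $\Sigma_0$. Since $\tau$ reverses orientation, $M$ reverses the orientation of $\Sigma_0$.

But $R$ preserves the orientation of every sphere or plane that it leaves invariant. This is trivial for the identity. For $R_{\pi/2}$, these are the spheres centred on the axis and the horizontal planes. This is a contradiction. ∎

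## 4. A comparison surface and the proof of Theorem A

**Lemma 3.** *There is $F\in\mathcal C$ with $E(F)=4\pi$ and $W(F)=8\pi n$ whose mean curvature is unbounded near a point with $m=0$.*

*Proof.* With $z=e^s$, consider the null meromorphic form
$$\Phi=\big(1-z^2,\ i(1+z^2),\ 2z\big)\frac{z^{n-2}(z^{2n}+1)}{(z^{2n}-1)^2}\,dz
=(-\sinh s,\ i\cosh s,\ 1)\frac{\cosh ns}{\sinh^2ns}\,ds .$$
The second expression shows two symmetries:

- $s\mapsto s+i\pi/n$ pulls $\Phi$ back to $-R_{\pi/n}\Phi$;
- $s\mapsto-\bar s$ pulls $\Phi$ back to $\operatorname{diag}(1,1,-1)\overline\Phi$.

The poles of $\Phi$ are the $2n$-th roots of unity. At $s=0$,
$$\Phi=n^{-2}\big[(0,i,1)s^{-2}-(1,0,0)s^{-1}+O(1)\big]ds.\tag{5}$$
The residue is real. By the first symmetry, so are all the others.

Hence $X=\operatorname{Re}\int\Phi$ is a well-defined branched minimal surface with $2n$ ends. Its Gauss map is $z$ in stereographic coordinates, so $E(X)=-\int K=4\pi$. The form $\Phi$ has simple zeros where $z^{2n}=-1$, and it vanishes to order $n-2$ at $0$ and $\infty$. So the total branching order is $4n-4$.

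In both cases $\tau$ is the map $s\mapsto-\bar s+3\pi i/n$. The two symmetries give
$$\tau^*dX=R_{\pi+3\pi/n}\,dX=R\,dX .$$
So $X\circ\tau=RX+c$ for a constant $c$. The map $x\mapsto Rx+c$ has finite order because $\tau$ does. It therefore has a fixed point and is conjugate to $R$.

Choose $x_0$ outside the image of $X$ and put $F=I_{x_0}\circ X$. Its mean curvature is $\pm2(X-x_0)\cdot\nu_X$. Near $s=0$, (5) gives
$$|X|\asymp|s|^{-1},\qquad |dX|\asymp|s|^{-2},\qquad \nu_X=\pm(1,0,0)+O(|s|),$$
$$(X-x_0)\cdot\nu_X=\mp n^{-2}\log|s|+O(1).$$
So near each end the conformal factor of $F$ is bounded above and below, and its mean curvature is square integrable but unbounded. Thus $F\in\mathcal C$, with $m=0$ at the ends. Finally $N(F)=2n-1$, and (2) gives $W(F)=8\pi n$. ∎

For each integer $k\ge2n-1$, let $f_k$ minimize $E$ on $\mathcal C_{4\pi(k+1)}$, and put $e_k=E(f_k)$. The surface $F$ belongs to this class. By Lemma 2 it is not a minimizer, since it is not smooth at a point with $m=0$. Hence
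$$0<e_k<4\pi,\qquad N(f_k)\le k,\qquad W(f_k)=4\pi N(f_k)+e_k\notin4\pi\mathbb Z.\tag{6}$$
By Lemma 2 and (F2), each $f_k$ is a true branched Willmore sphere that is not conformally minimal.

**Proof of Theorem A.** First let $f$ be any true branched Willmore sphere that is not conformally minimal. By (F5) and (F6), $\mathcal Q\not\equiv0$, and its poles lie at branch points and have order at most two. The divisor of a quartic differential on $\hat{\mathbb C}$ has degree $-8$. So $f$ has at least four branch points. Then $N(f)\ge3$ and $W(f)>12\pi$. This proves the claim made after Theorem A.

Now take $n=2$ and $f=f_3$. By (6), $N(f)\le3$, that is, $b(f)\le4$. So there are exactly four branch points, each with $m=1$, and
$$W(f)=12\pi+e_3\in(12\pi,16\pi).$$
The degree count forces $\mathcal Q$ to have four double poles and no zeros.

Suppose that $f=g\circ\varpi$, where $\varpi$ is a conformal branched covering of degree at least two onto a closed surface. That surface is a sphere or a projective plane. By (F2), each point has at most three preimages under $f$, counted with multiplicity. So $g$ is injective and unbranched. Its domain is then a sphere, because $\mathbb{RP}^2$ does not embed in $\mathbb R^3$. The residues of $g$ vanish, so $g$ is smooth by (F5). Bryant's theorem makes $g$, and hence $f$, conformally minimal. This is a contradiction. ∎

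By (1), the second envelope of this sphere is an immersion at every unbranched non-umbilic point. For immersed Willmore spheres it is always constant.

## 5. Lowering $E$ by adding two branch points

We write $w$ for a complex coordinate on the horizontal plane and put $P(w)=\operatorname{Re}w^2$, so that $P_{ww}=1$. Area integrals in this section use Lebesgue measure $d^2w$. For the graph of a function $\phi$ with $\|\phi\|_{C^2}=O(t)$,
$$(H^2-K)\,d\mu=\big(4|\phi_{ww}|^2+O(t^4)\big)\,d^2w.\tag{7}$$

For $\rho>1$ let
$$\Sigma_\rho=\{(w,y)\in\mathbb C^2:\ y^2=w^2-1,\ |w|\le\rho\}.$$
This is an annulus that doubly covers the disc $D_\rho=\{|w|\le\rho\}$, with ramification over $\pm1$. Over $D_\rho\setminus[-1,1]$ it has two sheets. The *upper* sheet is the one on which
$$y=w+\sum_{j\ge1}c_jw^{-j}\quad(|w|>1),\qquad c_1=-\tfrac12 .$$

**Lemma 4.** *There are $\rho>1$, $\alpha>0$ and a smooth function $U:\Sigma_\rho\to\mathbb R$ such that:*

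1. *$U=P$ near the upper boundary circle;*
2. *$U=\alpha|w|^2$ near the lower boundary circle;*
3. *$U=\frac12(P+\alpha|w|^2)$ near the two ramification points;*
4. *$\int_{\Sigma_\rho}|U_{ww}|^2<\pi\rho^2$.*

*Proof.* Call a function on $\Sigma_\rho$ *odd* if it changes sign under $y\mapsto-y$. For odd $v$, put
$$J(v)=\int_{\text{upper sheet}}|v_{ww}|^2-\pi\rho^2 .$$
We start from the odd function
$$h=\operatorname{Re}(wy)-\log|w+y|,\qquad h_w=y .$$
The modifications below are described on the upper sheet and extended oddly. We take $\rho>6$.

*Step 1: the initial value.* On the upper sheet, $y$ maps $\mathbb C\setminus[-1,1]$ biholomorphically onto $\mathbb C\setminus[-i,i]$. So $\int|y'|^2$ is the area enclosed by the image of $|w|=\rho$, and
$$J(h)=-\pi\sum_{j\ge1} j|c_j|^2\rho^{-2j}\le0 .$$

*Step 2: a strict gain.* Fix a smooth real function $\psi$ with $\psi=0$ for $|w|\le2$ and $\psi=|w|^2$ for $|w|\ge3$. Then $\psi_{ww}$ is supported in $2\le|w|\le3$. By Stokes' theorem,
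$$\int h_{ww}\,\psi_{\bar w\bar w}=\frac1{2i}\oint_{|w|=3}y'(w)\,w\,dw=\frac\pi2 .$$
Therefore
$$J(h-\alpha\psi)\le-\pi\alpha+\alpha^2\int|\psi_{ww}|^2 .$$
Fix $\alpha>0$, independent of $\rho$, so small that the right side is at most $-\pi\alpha/2$.

*Step 3: the boundary.* Put $r=h-P$. For large $|w|$ we have $r=O(\log|w|)$, $\nabla r=O(|w|^{-1})$ and $\nabla^2r=O(|w|^{-2})$. Choose a cutoff $\zeta$ that vanishes for $|w|\le\rho/2$, equals $1$ for $|w|\ge3\rho/4$, and satisfies $|\nabla^j\zeta|\le C\rho^{-j}$ for $j\le2$.

On the support of $\zeta$ we have $(h-\alpha\psi)_{ww}=1+r_{ww}$. So subtracting $\zeta r$ from $h-\alpha\psi$ changes $J$ by
$$-2\operatorname{Re}\int(\zeta r)_{ww}+O(\rho^{-2}\log^2\rho).$$
The integral vanishes, because
$$\int(\zeta r)_{ww}=\frac i2\oint_{|w|=\rho}\sum_{j\ge1}c_jw^{-j}\,d\bar w=0 .$$
Fix $\rho$ so large that $J(h-\alpha\psi-\zeta r)<0$.

*Step 4: the ramification points.* Near $w=\pm1$ we have $|\nabla^jh|\le C|w\mp1|^{3/2-j}$ for $j=0,1,2$. Multiply the function from Step 3 by a standard cutoff in $w$ that vanishes within distance $\delta$ of $\pm1$ and equals $1$ beyond distance $2\delta$. This changes $J$ by $O(\delta)$.

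For small $\delta$ we obtain a smooth odd function $v$ with $J(v)<0$. It vanishes near the ramification points and equals $P-\alpha|w|^2$ near the upper boundary. Put
$$U=\tfrac12\big(P+\alpha|w|^2+v\big).$$
Properties 1–3 follow. Adding the contributions of the two sheets gives property 4:
$$\int_{\Sigma_\rho}|U_{ww}|^2=\frac14\int_{\text{upper sheet}}\big(|1+v_{ww}|^2+|1-v_{ww}|^2\big)=\pi\rho^2+\tfrac12J(v)<\pi\rho^2 .\qquad∎$$

**Lemma 5 (grafting).** *There is a universal constant $\theta<1$ with the following property. Let $f$ be a smooth conformal immersion near a non-umbilic point $p$. There are closed discs $\Delta_{p,t}$ that shrink to $p$ and are asymptotically round as $t\to0$. For all small $t$, the surface $f|_{\Delta_{p,t}}$ can be replaced by a branched disc $g$ in $S^3$ such that:*

- *$g$ agrees with $f$ near the boundary;*
- *$g$ has exactly two branch points, each with $m=1$;*
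- *$E(g)\le\theta\,E(f|_{\Delta_{p,t}})$.*

*Proof.* Apply a Möbius transformation taking $f(p)$ to $0$ and the mean curvature sphere at $p$ to the horizontal plane. After a rotation and a dilation, the surface is locally the graph of $P+O(|w|^3)$.

Dilate further by $1/t$. Over $D_\rho$ the surface is now the graph of $tP+t^2G_t$, with $G_t$ bounded in $C^2(D_\rho)$ as $t\to0$. Let $\Delta_{p,t}$ be the corresponding part of the domain. These discs are asymptotically round because $f$ is conformal.

Let $S_t$ be the sphere of radius $1/(2\alpha t)$ that touches the horizontal plane from above at $0$. Its lower cap over $D_\rho$ is the graph of $t\alpha|w|^2+t^2\tilde G_t$, with $\tilde G_t$ bounded in $C^2(D_\rho)$.

Choose cutoffs $\chi_+$ and $\chi_-$ on $\Sigma_\rho$, supported in thin collars of the upper and lower boundary circles and equal to $1$ near those circles. Consider the map
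$$\Sigma_\rho\to\mathbb C\times\mathbb R,\qquad (w,y)\mapsto\big(w,\ tU+t^2\chi_+G_t+t^2\chi_-\tilde G_t\big).$$
It agrees with the original surface near the upper boundary and with $S_t$ near the lower boundary. Along the lower boundary, attach the complement of the cap in $S_t$. The result is a disc $g$.

Away from the two ramification points, $g$ is a smooth immersion. Near each of them it is, by property 3, a double cover of a smooth graph. The square root of an isothermal coordinate on that graph is a conformal chart, and in this chart $m=1$.

The spherical part contributes nothing to $E$. So (7) gives
$$E(g)=4t^2\int_{\Sigma_\rho}|U_{ww}|^2+O(t^3),\qquad E(f|_{\Delta_{p,t}})=4\pi\rho^2t^2+O(t^3).$$
Any $\theta$ strictly between $(\pi\rho^2)^{-1}\int_{\Sigma_\rho}|U_{ww}|^2$ and $1$ therefore works. Undoing the Möbius transformations completes the proof. ∎

## 6. Proofs of Theorem B and Corollary C

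Take $n=3$. Then $\mathcal C$ consists exactly of the lifts of branched projective planes. Every $f\in\mathcal C$ satisfies $\nu\circ\tau=-\nu$. Mollifying $\nu$ with a rotation-invariant kernel and normalizing gives smooth odd maps that converge to $\nu$ in $W^{1,2}$. By Borsuk's theorem, $N(f)$ is odd.

**Degrees and strict monotonicity.** We show by induction that $N(f_k)=k$ and $e_{k+2}<e_k$ for odd $k\ge5$.

The projective plane does not embed in $\mathbb R^3$, so some point has at least four preimages under $f_5$. By (F2), $W(f_5)\ge16\pi$. Now (6) gives $4\le N(f_5)\le5$, and parity gives $N(f_5)=5$.

Suppose $N(f_k)=k$. Since $e_k>0$, the surface $f_k$ has a smooth non-umbilic point. Graft there and at the antipodal point. This gives $g\in\mathcal C$ with $N(g)=k+2$ and $E(g)<e_k<4\pi$. Hence $W(g)<4\pi(k+3)$, and so $e_{k+2}<e_k$.

If $N(f_{k+2})\le k$, then $W(f_{k+2})<4\pi(k+1)$ by (6), which would give $e_{k+2}\ge e_k$. So $k<N(f_{k+2})\le k+2$, and parity gives $N(f_{k+2})=k+2$.

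By (2), $b(f_k)=2k-2$ and $W(f_k)=4\pi k+e_k$. By (4), the quotient projective plane minimizes $W$ among those of total branching order $k-1$.

**The limit of $e_k$.** Let $e_\infty=\lim e_k$, and fix $k$. Let $\Omega$ be the open set of unbranched non-umbilic points of $f_k$ in $\{|z|<1\}$. The measure $(H^2-K)\,d\mu$ is absolutely continuous and gives $\Omega$ mass $e_k/2$.

The sufficiently small discs $\Delta_{p,t}\subset\Omega$ of Lemma 5 form a Vitali cover of $\Omega$ by closed sets of bounded eccentricity. So finitely many disjoint ones carry mass at least $e_k/4$. Graft in these discs and in their antipodes. The result is some $g\in\mathcal C$ with
$$E(g)\le e_k-(1-\theta)\frac{e_k}2=\frac{1+\theta}2\,e_k .$$
Since $g\in\mathcal C_\Lambda$ for all large $\Lambda$, we have $e_\infty\le\frac{1+\theta}2e_k$. Letting $k\to\infty$ gives $e_\infty=0$. Together with (6), this proves Theorem B. ∎

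**Proof of Corollary C.** For an integer $\ell\ge1$, the map $z\mapsto f_k(z^\ell)$ is a branched Willmore sphere. Its residues are integer multiples of those of $f_k$, so it is true. It has $E=\ell e_k$. Since $e_k>0$ and $e_k\to0$, these numbers are dense in $[0,\infty)$. By (2), $W\equiv E$ modulo $4\pi$. ∎

## References

Theorem numbers in [KL] and [LN] refer to the arXiv versions.

- [BK] M. Bauer, E. Kuwert, *Existence of minimizing Willmore surfaces of prescribed genus*, Int. Math. Res. Not. (2003), 553–576.
- [BLM] Y. Bernard, P. Laurain, N. Marque, *Energy estimates for the tracefree curvature of Willmore surfaces and applications*, arXiv:2009.10180.
- [BR] Y. Bernard, T. Rivière, *Singularity removability at branch points for Willmore surfaces*, Pacific J. Math. 265 (2013).
- [B1] R. Bryant, *A duality theorem for Willmore surfaces*, J. Differential Geom. 20 (1984).
- [B2] R. Bryant, *Surfaces in conformal geometry*, Proc. Sympos. Pure Math. 48 (1988).
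- [BMP] F. Burstall, E. Musso, M. Pember, *Quartic differentials and harmonic maps in conformal surface geometry*, arXiv preprint, July 2020.
- [CL] J. Chen, Y. Li, *Bubble tree of branched conformal mappings and applications to the Willmore functional*, Amer. J. Math. 136 (2014).
- [Ku] R. Kusner, *Conformal geometry and complete minimal surfaces*, Bull. Amer. Math. Soc. 17 (1987).
- [KL] E. Kuwert, Y. Li, *$W^{2,2}$-conformal immersions of a closed Riemann surface into $\mathbb R^n$*, Comm. Anal. Geom. 20 (2012); arXiv:1007.3967.
- [KS] E. Kuwert, R. Schätzle, *Removability of point singularities of Willmore surfaces*, Ann. of Math. 160 (2004).
- [LN] T. Lamm, H. T. Nguyen, *Branched Willmore spheres*, J. Reine Angew. Math. 701 (2015); arXiv:1112.2877.
- [LMR] T. Lan, D. Martino, T. Rivière, *The analysis of Willmore surfaces and its generalizations in higher dimensions*, arXiv:2511.01777.
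- [Ma] D. Martino, *Classification of branched Willmore spheres*, arXiv:2306.07965.
- [MR] A. Michelat, T. Rivière, *The classification of branched Willmore spheres in the 3-sphere and the 4-sphere*, Ann. Sci. Éc. Norm. Supér. 55 (2022); arXiv:1706.01405.
- [Pa] R. Palais, *The principle of symmetric criticality*, Comm. Math. Phys. 69 (1979).
- [R1] T. Rivière, *Analysis aspects of Willmore surfaces*, Invent. Math. 174 (2008).
- [R2] T. Rivière, *Variational principles for immersed surfaces with $L^2$-bounded second fundamental form*, J. Reine Angew. Math. 695 (2014); arXiv:1007.2997.
- [RT] H. Rosenberg, É. Toubiana, *Complete minimal surfaces and minimal herissons*, J. Differential Geom. 28 (1988).
- [Si] L. Simon, *Existence of surfaces minimizing the Willmore functional*, Comm. Anal. Geom. 1 (1993).
- [Ta] C. H. Taubes, *The existence of anti-self-dual conformal structures*, J. Differential Geom. 36 (1992).
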